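\documentclass[11pt,draftcls,onecolumn]{IEEEtran}
\usepackage{cite,amsfonts,amssymb,amsmath,bm}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\conv}{conv}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
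\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vM}{\bm{M}}
\newcommand{\vN}{\bm{N}}
\newcommand{\va}{\bm{a}}
\newcommand{\vb}{\bm{b}}
\newcommand{\vd}{\bm{d}}
\newcommand{\vm}{\bm{m}}
\newcommand{\vn}{\bm{n}}
\newcommand{\vs}{\bm{s}}
\newcommand{\vt}{\bm{t}}
\newcommand{\vy}{\bm{y}}
\newcommand{\vmu}{\bm{\mu}}
\newcommand{\vnu}{\bm{\nu}}

\begin{document}
\title{On the Exact Feasibility Condition for Interference Alignment and the Degrees of Freedom of a MIMO Interference Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a $K$-user MIMO interference channel with generic coefficients. Razaviyayn, Lyubeznik and Luo showed that linear interference alignment without channel extension needs at least as many unknowns as equations, and that this count suffices under a divisibility hypothesis. We give a condition that is necessary and sufficient for all numbers of antennas and streams, and that can be checked by linear programming. When $K\ge3$ and every user has $M$ transmit and $N$ receive antennas, we find the largest total degrees of freedom (DoF) of such schemes in closed form. It equals $\lfloor K(M+N)/(K+1)\rfloor$ whenever $M^2+N^2\le (K-1)MN$. We then drop the restriction to linear schemes and determine the information theoretic DoF region of almost every channel, for arbitrary numbers of antennas. This proves the conjectured optimality of the decomposition bound $MN/(M+N)$ and the spatial scale invariance conjecture. The conjecture that every proper system inside the DoF region is feasible turns out to be true for symmetric systems and false in general.
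\end{abstract}

\section{Introduction}

Consider $K$ pairs of multi-antenna transmitters and receivers that use the same band at the same time, so that each receiver hears all $K$ signals and wants only one. The capacity region $\mathcal C(\rho)$ of this interference channel at transmit power $\rho$ is unknown. Its first order behavior for large $\rho$ is described by the degrees of freedom (DoF) region \cite{CJ}
\begin{equation}\label{DoF}
\cD=\Big\{\vd\in\mathbb R_+^K \;\Big|\; \bm w\cdot\vd\le\limsup_{\rho\to\infty}\ \sup_{\bm R\in\mathcal C(\rho)}\frac{\bm w\cdot\bm R}{\log\rho}\quad\forall\,\bm w\in\mathbb R_+^K\Big\}
\end{equation}
and by the total DoF $\eta=\max_{\vd\in\cD}\sum_kd_k$. Two questions arise. Which tuples $\vd$ can be reached by linear beamforming in a single channel use? And what is $\cD$ itself?

For the first question, Yetis \emph{et al.}\ \cite{Yetis} called a system \emph{proper} if no subset of its zero-forcing equations has more equations than unknowns. The starting point of the present work is the paper of Razaviyayn, Lyubeznik and Luo \cite{RLL}. They proved that properness is necessary, and that it is sufficient if all users send $d$ streams and $d$ divides every number of antennas. For a symmetric system, with $M$ transmit antennas, $N$ receive antennas and $d$ streams per user, properness reads $Kd\le K(M+N)/(K+1)$. Bresler, Cartwright and Tse \cite{BCT} independently proved a necessary condition of this kind, and proved sufficiency for symmetric systems with $M=N$ and $K\ge3$. The symmetric three-user case was solved in \cite{BCT,WGJ}. For more users and $M^2+N^2>(K-1)MN$, a piecewise linear answer was found in \cite{WSJ,LY}, where the numbers of antennas may be scaled by a common factor. For general systems there are sufficient conditions \cite{RLW} and a randomized polynomial time test \cite{GBS}. A conjecture of Yetis \emph{et al.}, in the form recorded in \cite{WSJ}, asserts that every proper tuple in $\cD$ is feasible.

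For the second question, the DoF are known for two users \cite{JF}, for three users with $M\times N$ antennas \cite{WGJ}, and for $K$ such users at various ratios $M/N$ \cite{CJ,GJ,GMK,WSJ,LY}. The \emph{decomposition bound} of $MN/(M+N)$ DoF per user is always achievable \cite{GMK}. Wang, Sun and Jafar \cite{WSJ} conjectured that it is optimal in most of the range $M^2+N^2\le(K-1)MN$, and verified this in many cases. They also record Jafar's conjecture that scaling all numbers of antennas scales the DoF by the same factor.

In this paper we answer both questions for arbitrary numbers of antennas. Theorem~\ref{thm:main} replaces properness by an exact condition and gives a deterministic polynomial time test. Theorem~\ref{thm:sym} solves this condition for $M\times N$ antennas. It decides every symmetric system and gives the largest total DoF over all tuples, equal or not. Theorem~\ref{thm:region} determines $\cD$. Together they settle the three conjectures just mentioned.

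The approach is to regard the cross channels as a representation of a quiver. After this translation, Theorem~\ref{thm:main} follows from results of Schofield \cite{Schofield}, King \cite{King}, and Knutson and Tao \cite{KT}; linear programs of the same type were used for quivers in \cite{CCK,VW}. Most of the new work lies in Theorems~\ref{thm:sym} and~\ref{thm:region}. The closest precedent for Theorem~\ref{thm:sym} is Reineke's criterion for Kronecker quivers \cite[Prop.~3.4]{Reineke}. The outer bound in Theorem~\ref{thm:region} rests on a noisy form of the entropy inequality of Anantharam, Jog and Nair \cite{AJN}, which was connected to quivers in \cite{CD}. Recently, Sun \cite{Sun} used the related geometry of generic subspaces to find the capacity of symmetric distributed linear computation, and of a many-to-one interference channel, over large finite fields.

\section{System Model}

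Transmitter $j$ has $M_j$ antennas and average power at most $\rho$. Receiver $k$ has $N_k$ antennas and observes
\[
\mathbf y_k=\sum_{j=1}^K\bH_{kj}\mathbf x_j+\mathbf z_k ,
\]
where $\mathbf z_k$ is standard complex Gaussian noise. The matrices $\bH_{kj}\in\C^{N_k\times M_j}$ are constant and known to all nodes. A property is \emph{generic} if it holds outside a proper algebraic subset. An integer tuple $\vd\ge0$ is \emph{feasible} if, for generic channels, there are $\bV_k\in\C^{M_k\times d_k}$ and $\bU_k\in\C^{N_k\times d_k}$ with
\begin{equation}\label{IA}
\bU_k^H\bH_{kj}\bV_j=\mathbf 0\quad(j\ne k),\qquad \rank(\bU_k^H\bH_{kk}\bV_k)=d_k .
\end{equation}
In a \emph{generic $L$-fold extension}, each $\bH_{kj}$ is replaced by a block diagonal matrix with $L$ blocks, all blocks being jointly generic. We write $\vM=(M_k)$, $\vN=(N_k)$, $\one=(1,\dots,1)$ and $D=\sum_kd_k$.

For $\vm,\vn\in\mathbb Z_+^K$, let $\cR(\vm,\vn)$ be the space of tuples $\bB=(\bB_{kj})_{k\ne j}$ with $\bB_{kj}\in\C^{n_k\times m_j}$. A \emph{subrepresentation} of $\bB$ is a family of subspaces $\cX_j\subseteq\C^{m_j}$ and $\cY_k\subseteq\C^{n_k}$ such that $\bB_{kj}\cX_j\subseteq\cY_k$ for all $k\neq j$. Its dimension is $(\vs,\vt)$, where $s_j=\dim\cX_j$ and $t_k=\dim\cY_k$. One may think of $\cX_j$ as a signal space and of $\cY_k$ as an interference space. Define
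\[
\cS(\vm,\vn)=\{(\vs,\vt)\mid\text{every $\bB\in\cR(\vm,\vn)$ has a subrepresentation of dimension $(\vs,\vt)$}\}.
\]
Since Grassmannians are projective, the tuples $\bB$ with a subrepresentation of a given dimension form a Zariski closed set. So the dimensions that occur for a generic $\bB$ are exactly those in $\cS(\vm,\vn)$. It follows that
\begin{equation}\label{feas}
\vd\text{ is feasible}\iff(\vd,\vN-\vd)\in\cS(\vM,\vN).
\end{equation}
Indeed, let $\cX_j$ be the range of $\bV_j$ and $\cY_k$ the kernel of $\bU_k^H$. The equations in \eqref{IA} say that these form a subrepresentation of the cross channels. Once such subspaces are chosen, the rank conditions hold for almost all direct channels. Finally, the set of channels for which \eqref{IA} is solvable is constructible by Chevalley's theorem, so it is generic as soon as it has positive measure.

We will use four elementary properties.
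\begin{enumerate}
\item[(P1)] Membership in $\cS(\vm,\vn)$ is preserved by lowering $\vs$ and raising $\vt$, within $\vs\ge0$ and $\vt\le\vn$.
\item[(P2)] $(\vs,\vt)\in\cS(\vm,\vn)$ if and only if $(\vn-\vt,\vm-\vs)\in\cS(\vn,\vm)$. (Take adjoints and orthogonal complements.)
\item[(P3)] If $(\vs,\vt)\in\cS(\vm,\vn)$, $\vm'\ge\vm$ and $\vn'\ge\vn$, then $(\vs,\vt+\vn'-\vn)\in\cS(\vm',\vn')$. (Ignore the extra antennas.)
\item[(P4)] The dimension of a subrepresentation of $\bB'\oplus\bB''$ is the sum of the dimensions of subrepresentations of $\bB'$ and of $\bB''$. (Intersect with the first summand and project to the second.)
\end{enumerate}

\section{Determining the DoF Achievable via Linear Interference Alignment}

Our first theorem characterizes feasibility with no assumption of symmetry or divisibility.

\begin{thm}\label{thm:main}
Let $\vd$ be an integer tuple with $0\le d_k\le\min\{M_k,N_k\}$ for all $k$. The following are equivalent.
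\begin{enumerate}
\item[(a)] The tuple $\vd$ is feasible.
\item[(b)] Every $(\vs,\vt)\in\cS(\vd,\vN-\vd)$ satisfies
\begin{equation}\label{horn}
\sum_j(D-M_j)s_j\le\sum_kd_kt_k .
\end{equation}
\item[(c)] There are matrices $\bB_{kj}\in\C^{(N_k-d_k)\times d_j}$, $k\ne j$, such that
\begin{equation}\label{matrix}
\sum_{j:\,j\ne k}\bB_{kj}\bB_{kj}^H\preceq d_k\bI\quad\forall k,\qquad
\sum_{k:\,k\ne j}\bB_{kj}^H\bB_{kj}\succeq(D-M_j)\bI\quad\forall j .
\end{equation}
\end{enumerate}
Moreover, (c) is equivalent to the solvability of an explicit linear program. Feasibility can thus be decided deterministically in time polynomial in $\sum_k(M_k+N_k)$.
\end{thm}

\begin{corollary}\label{co:scale}
For every integer $h\ge1$, the tuple $\vd$ is feasible with antennas $(\vM,\vN)$ if and only if $h\vd$ is feasible with antennas $(h\vM,h\vN)$.
\end{corollary}

The choice $(\vs,\vt)=(\vd,\vN-\vd)$ in \eqref{horn} gives the count of all equations and unknowns from \cite{RLL}:
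\begin{equation}\label{count}
D^2+\sum_kd_k^2\le\sum_k(M_k+N_k)d_k .
\end{equation}
Other choices detect obstructions that neither counting nor information theory can see.

\medskip\noindent\textbf{Example 1.}
Let $K=5$, $\vd=2\cdot\one$ and $\vM=\vN=(4,4,4,9,9)$. Each cross link gives $4$ equations. A node with four antennas has $4$ unknowns, and one with nine has $14$. Charge a link between nodes of equal size half to each end, and any other link to its larger end. Every node is charged exactly its number of unknowns, so the system is proper. It also lies in $\cD$, since four antennas per node already give two DoF per user \cite{GMK}. However,
\[
\vs=(2,2,2,1,1),\qquad\vt=(2,2,2,6,6)
\]
belongs to $\cS(\vd,\vN-\vd)$. To see this, take full spaces for the first three users. Let $\cY_4,\cY_5\subset\C^7$ be hyperplanes containing the images of $\cX_1,\cX_2,\cX_3$. Let $\cX_4,\cX_5\subset\C^2$ be lines mapped into $\cY_5$ and $\cY_4$, respectively. Now \eqref{horn} reads $38\le36$. So the system is infeasible, and the conjecture of Yetis \emph{et al.}\ fails in general.

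\subsection{Algebraic Preliminaries}

We recall three known results. The first describes the sets $\cS$ recursively.

\begin{fact}[{Schofield \cite[Thms.~3.3 and 5.4]{Schofield}}]\label{f:sch}
Let $0\le\va\le\vm$ and $0\le\vb\le\vn$. Then $(\va,\vb)\in\cS(\vm,\vn)$ if and only if every $(\vs,\vt)\in\cS(\va,\vb)$ satisfies
\[
\sum_js_j(m_j-a_j)+\sum_kt_k(n_k-b_k)\ge\sum_{k\ne j}s_j(n_k-b_k).
\]
\end{fact}
Since $(\va,\vb)\in\cS(\va,\vb)$, it follows that every $(\vs,\vt)\in\cS(\vm,\vn)$ satisfies
\begin{equation}\label{euler}
\sum_js_j(m_j-s_j)+\sum_kt_k(n_k-t_k)-\sum_{k\ne j}s_j(n_k-t_k)\ge0 .
\end{equation}

A representation of a quiver (a finite directed graph) places a space $\C^{\alpha_v}$ at each vertex $v$ and a linear map on each arrow. A subrepresentation is a family of subspaces $\cX_v$ respected by all the maps. The orbit of a representation consists of those obtained from it by changes of basis at the vertices.

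\begin{fact}[{King \cite[Secs.~3 and 6]{King}}]\label{f:king}
Let $\theta_v$ be integers with $\sum_v\theta_v\alpha_v=0$. Suppose that $\sum_v\theta_v\dim\cX_v\ge0$ for every subrepresentation of a given representation. Then the closure of its orbit contains a representation $(\bB_e)$ with
\[
\sum_{e\text{ into }v}\bB_e\bB_e^H-\sum_{e\text{ out of }v}\bB_e^H\bB_e=\theta_v\bI\qquad\forall v .
\]
\end{fact}

\begin{fact}[Knutson and Tao \cite{KT}]\label{f:kt}
Three nonincreasing vectors in $\mathbb R^n$ are the spectra of Hermitian matrices $\bA$, $\bA'$ and $\bA+\bA'$ if and only if they are the boundary data of a real hive. This is an explicit system of $O(n^2)$ linear constraints with coefficients $0,\pm1$ on the three vectors and $O(n^2)$ auxiliary variables.
\end{fact}

For weights $\vmu,\vnu\in\mathbb R^K$, consider the following conditions on $\bB\in\cR(\vm,\vn)$ and on Hermitian matrices $\bC_j$:
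\begin{equation}\label{scaled}
\sum_{j:\,j\ne k}\bB_{kj}\bB_{kj}^H\preceq\nu_k\bI,\qquad
\sum_{k:\,k\ne j}\bB_{kj}^H\bB_{kj}+\bC_j\succeq\mu_j\bI,\qquad\bC_j\succeq0 .
\end{equation}
The next lemma is used for both Theorem~\ref{thm:main} and Theorem~\ref{thm:region}.

\begin{lemma}\label{l:scale}
(i) If \eqref{scaled} holds, then every subrepresentation of $\bB$ satisfies $\vmu\cdot\vs-\vnu\cdot\vt\le\sum_j\tr\bC_j$.

(ii) Let $\bH\in\cR(\vm,\vn)$ and $\vmu,\vnu\in\mathbb Z_+^K$. Let $f\ge0$ be the maximum of $\vmu\cdot\vs-\vnu\cdot\vt$ over the subrepresentations of $\bH$. Then \eqref{scaled} has a solution with $\sum_j\tr\bC_j\le f$ in which $\bB$ is a limit of tuples $(\bF_k\bH_{kj}\bG_j)$ with $\bF_k,\bG_j$ invertible.
\end{lemma}

\begin{IEEEproof}
(i) Let $\bP_j$ and $\bQ_k$ be the orthogonal projections onto $\cX_j$ and $\cY_k$. Since $\bB_{kj}\bP_j=\bQ_k\bB_{kj}\bP_j$,
\[
\vmu\cdot\vs-\sum_j\tr\bC_j\le\sum_{k\ne j}\|\bB_{kj}\bP_j\|_F^2\le\sum_{k\ne j}\|\bQ_k\bB_{kj}\|_F^2\le\vnu\cdot\vt .
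\]

(ii) View $\bH$ as a representation of the quiver with an arrow from transmitter $j$ to receiver $k$ for each $k\ne j$. Add two vertices $o$ and $\infty$, each carrying $\C$. Add $n_k$ arrows from $o$ to receiver $k$, carrying the coordinate vectors. Add $m_j$ arrows from transmitter $j$ to $\infty$, carrying the coordinate functionals. Add one arrow from $o$ to $\infty$, carrying the identity. Give weight $-\mu_j$ to transmitter $j$, weight $\nu_k$ to receiver $k$, weight $f$ to $\infty$, and weight $\vmu\cdot\vm-\vnu\cdot\vn-f$ to $o$. The total weight is zero.

A subrepresentation that is nonzero at $o$ is full at $\infty$ and at all receivers, so its weight is $\vmu\cdot(\vm-\vs)\ge0$. Now take one that is zero at $o$. If $\vs=0$, its weight is clearly nonnegative. If $\vs\ne0$, it is full at $\infty$, and its weight is $f+\vnu\cdot\vt-\vmu\cdot\vs\ge0$. Thus Fact~\ref{f:king} applies. Let $\bC_j$ be the sum of $\bB_e^H\bB_e$ over the arrows from transmitter $j$ to $\infty$. The equations at the receivers and transmitters give \eqref{scaled}, and the equation at $\infty$ gives $\sum_j\tr\bC_j\le f$.
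\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{IEEEproof}
We prove slightly more. Let $0\le\va\le\vm$ and $0\le\vb\le\vn$, and put
\[
\vnu=\vn-\vb,\qquad\mu_j=\sum_{k:\,k\ne j}\nu_k-(m_j-a_j).
\]
We claim that the following are equivalent:
\begin{enumerate}
\item[(a$'$)] $(\va,\vb)\in\cS(\vm,\vn)$;
\item[(b$'$)] $\vmu\cdot\vs\le\vnu\cdot\vt$ on $\cS(\va,\vb)$;
\item[(c$'$)] some $\bB\in\cR(\va,\vb)$ satisfies \eqref{scaled} with all $\bC_j=\mathbf0$.
\end{enumerate}
By \eqref{feas}, the theorem is the case $(\va,\vb)=(\vd,\vN-\vd)$, $(\vm,\vn)=(\vM,\vN)$.

The equivalence of (a$'$) and (b$'$) is Fact~\ref{f:sch}. Condition (c$'$) implies (b$'$) by Lemma~\ref{l:scale}(i), since $\bB$ has a subrepresentation of each dimension in $\cS(\va,\vb)$. Suppose (b$'$) holds. By (P1) it still holds when each $\mu_j$ is replaced by $\max\{\mu_j,0\}$. Apply Lemma~\ref{l:scale}(ii) with these weights to a generic element of $\cR(\va,\vb)$. Here $f=0$, so all $\bC_j$ vanish and (c$'$) follows.

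It remains to turn \eqref{matrix} into a linear program. By the singular value decomposition, two positive semidefinite matrices have the form $\bB\bB^H$ and $\bB^H\bB$ exactly when they have the same nonzero eigenvalues. Take as variables the ordered squared singular values $\bm\lambda_{kj}\ge0$ of $\bB_{kj}$. Then \eqref{matrix} splits into $2K$ conditions, coupled only through the $\bm\lambda_{kj}$. Each asks for $K-1$ Hermitian matrices with prescribed spectra (the $\bm\lambda_{kj}$ padded with zeros) whose sum has all eigenvalues at most $d_k$, or at least $D-M_j$. Add the spectra of the partial sums as variables, and impose Fact~\ref{f:kt} on each addition. Solutions for consecutive additions can be matched by unitary conjugation. So this linear program, which has polynomial size, is equivalent to \eqref{matrix}.
\end{IEEEproof}

Corollary~\ref{co:scale} is a special case of the equivalence
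\begin{equation}\label{sat}
(\va,\vb)\in\cS(\vm,\vn)\iff(h\va,h\vb)\in\cS(h\vm,h\vn).
\end{equation}
For the forward direction, replace $\bB_{kj}$ by $\sqrt h\,\bB_{kj}\otimes\bI_h$ in (c$'$). For the reverse direction, let $(\vs,\vt)\in\cS(\va,\vb)$. Then $(h\vs,h\vt)\in\cS(h\va,h\vb)$ by the forward direction, and (b$'$) for the scaled system gives $\vmu\cdot\vs\le\vnu\cdot\vt$.

\subsection{The Symmetric Case}

Now let $K\ge3$, and let $M_k=M$ and $N_k=N$ for all $k$. Put $\kappa=K-1$ and
\[
p_0=0,\qquad p_1=1,\qquad p_{i+1}=\kappa p_i-p_{i-1},\qquad\xi=\frac{\kappa+\sqrt{\kappa^2-4}}2 .
\]
For $i\ge1$, the ratios $p_{i-1}/p_i$ increase from $0$ toward $1/\xi$, and the ratios $p_{i+1}/p_i$ decrease from $\kappa$ toward $\xi$. Define
\[
\Gamma=\Big\{\frac{p_{i-1}}{p_i}\Big\}_{i\ge1}\cup\Big[\frac1\xi,\xi\Big]\cup\Big\{\frac{p_{i+1}}{p_i}\Big\}_{i\ge1},\qquad
\delta=\max_{\sigma\in\Gamma}\ \min\Big\{\frac M{K-\sigma},\frac N{1+\sigma}\Big\}.
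\]
The set $\Gamma\subset[0,\kappa]$ is compact and invariant under $\sigma\mapsto\kappa-\sigma$. Its middle interval is given by $\sigma(\kappa-\sigma)\ge1$. By the recursion, each \emph{gap} $(\sigma',\sigma'')$ of $\Gamma$, meaning each component of $[0,\kappa]\setminus\Gamma$, satisfies
\begin{equation}\label{gap}
\sigma'+1/\sigma''=\kappa .
\end{equation}
Call an integer vector \emph{balanced} if any two of its entries differ by at most one.

\begin{thm}\label{thm:sym}
Every feasible tuple satisfies $D\le K\delta$, and every balanced tuple $\vd\ge0$ with $D\le K\delta$ is feasible. Hence $d\cdot\one$ is feasible if and only if $d\le\delta$, and the largest total DoF achievable by linear interference alignment without channel extension is $\lfloor K\delta\rfloor$. If $M^2+N^2\le(K-1)MN$, then $\delta=(M+N)/(K+1)$.
\end{thm}

\begin{IEEEproof}
The two terms in the definition of $\delta$ are monotone in opposite directions. Both equal $(M+N)/(K+1)$ at $\sigma_0=(KN-M)/(M+N)$. The last assertion therefore follows from
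\[
\sigma_0(\kappa-\sigma_0)-1=\frac{(K+1)(\kappa MN-M^2-N^2)}{(M+N)^2}.
\]
For the rest, assume $D>0$ and put $\bar d=D/K$. The inequality $\bar d\le\delta$ says that the interval
\[
\cI=[\,K-M/\bar d,\ N/\bar d-1\,]
\]
meets $\Gamma$. Exchanging $M$ and $N$ replaces $\cI$ by $\kappa-\cI$, and it preserves feasibility by (P2).

We first prove achievability. Let $\vd$ be balanced and let $\cI$ meet $\Gamma$. Then $\bar d\le\min\{M,N\}$, and so $d_k\le\min\{M,N\}$ for all $k$.

\smallskip\noindent\emph{Case 1: $\cI$ contains one of the ratios $p_{i\pm1}/p_i$.}
We use the kernel construction behind the reflection functors of \cite{BGP} and the alignment chains of \cite{WGJ,LY}. After exchanging $M$ and $N$ if necessary, $p_{i+1}/p_i\in\cI$. This means
\begin{equation}\label{case1}
p_i(N-\bar d)\ge p_{i+1}\bar d,\qquad p_i(M-\bar d)\ge p_{i-1}\bar d .
\end{equation}
Define integers $w_h$ and integer vectors $\vy^h$ by $w_0=N$, $w_1=M$, $\vy^0=N\one-\vd$, $\vy^1=\vd$, and
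\[
w_{h+1}=\kappa w_h-w_{h-1},\qquad y_k^{h+1}=\sum_{j:\,j\ne k}y_j^h-y_k^{h-1}.
\]
Modulo multiples of $\one$, the sequence $\vy^h$ is $-\vd,\vd,0,-\vd,\vd,0,\dots$. So all $\vy^h$ and $w_h\one-\vy^h$ are balanced. A balanced vector with nonnegative (nonpositive) mean has nonnegative (nonpositive) entries. For $h\ge1$, the mean $\bar y^h$ of $\vy^h$ satisfies
\[
\bar y^h=p_h\bar d-p_{h-1}(N-\bar d),\qquad w_h-\bar y^h=p_h(M-\bar d)-p_{h-1}\bar d .
\]
By \eqref{case1}, we have $\bar y^{i+1}\le0$, and $\bar y^h\le w_h$ for $h\le i$. Let $g$ be the least positive index with $\bar y^{g+1}\le0$, so that $g\le i$. Then $\vy^{g+1}\le0$, and $0\le\vy^h\le w_h\one$ for $0\le h\le g$.

We show by descending induction that
\[
(\vy^h,\vy^{h-1})\in\cS(w_h\one,w_{h-1}\one),\qquad h=g,\dots,1 .
\]
The case $h=1$ is the feasibility of $\vd$. For $h=g$ we have $\sum_{j\ne k}y^g_j\le y_k^{g-1}$, so arbitrary subspaces $\cX_j$ will do. Let $h<g$ and $\bB\in\cR(w_h\one,w_{h-1}\one)$. The block row $[\bB_{kj}]_{j\ne k}$ has a kernel of dimension at least $w_{h+1}$. Choose an injection $\iota_k$ of $\C^{w_{h+1}}$ into this kernel. The components $\bB'_{jk}$ of the maps $\iota_k$ form an element of $\cR(w_{h+1}\one,w_h\one)$. By induction there are subspaces $\cX'_k$ and $\cX_j$, of dimensions $y_k^{h+1}$ and $y_j^h$, with $\bB'_{jk}\cX_k'\subseteq\cX_j$. Then $\iota_k\cX'_k$ lies in $\bigoplus_{j\ne k}\cX_j$ and is annihilated by the block row. Hence
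\[
\dim\sum_{j:\,j\ne k}\bB_{kj}\cX_j\le\sum_{j:\,j\ne k}y_j^h-y_k^{h+1}=y_k^{h-1},
\]
which completes the induction.

\smallskip\noindent\emph{Case 2: $\cI$ contains none of these ratios.}
The ratios accumulate at both ends of $[1/\xi,\xi]$ from the outside, so $\cI\subseteq[1/\xi,\xi]$. Let $e=\lceil\bar d\rceil$ and $\ell=Ke-D$. Thus $\ell$ users have $d:=e-1$ streams, and the other $K-\ell$ have $e$. Since $\cI$ is nonempty, $M+N\ge D+\bar d$, and so $M+N\ge D+e$. By (P3) we may lower $N$ until $M+N=D+e$. This leaves $\cI$ nonempty and inside $[1/\xi,\xi]$. We may also assume $N\le M$. Put $c=D-M=N-e$. Then
\begin{equation}\label{case2}
\cI=\Big[\frac c{\bar d},\frac{c+\ell/K}{\bar d}\Big],\qquad
1\le c\le\frac{\kappa e-\ell}2,\qquad\Big(\kappa-\frac c{\bar d}\Big)c\ge\bar d .
\end{equation}

Suppose $\vd$ is infeasible. By Theorem~\ref{thm:main}, some $(\vs,\vt)\in\cS(\vd,N\one-\vd)$ satisfies
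\begin{equation}\label{viol}
\sum_kd_kt_k<cS .
\end{equation}
Here $S=\sum_js_j$, and $0<S\le D$. Put also $T=\sum_kt_k$ and $R=\sum_k(N-d_k)=Kc+\ell$. For a pair $j<k$ write $\Delta x=x_j-x_k$, and recall that $K\sum_kx_ky_k=(\sum_kx_k)(\sum_ky_k)+\sum_{j<k}\Delta x\,\Delta y$. With this identity, $K$ times \eqref{euler} becomes
\[
S(D-S)-(\kappa S-T)(R-T)\ge\sum_{j<k}\big[(\Delta s)^2+\Delta s\,\Delta t+(\Delta t)^2+\Delta t\,\Delta d\big].
\]
Integers $u,v$ satisfy $u^2+uv+v^2\ge\lceil 3v^2/4\rceil\ge|v|$, and $|\Delta d|\le1$. So each bracket is nonnegative, and
\begin{equation}\label{totals}
(\kappa S-T)(R-T)\le S(D-S).
\end{equation}

If $\ell=0$, then \eqref{viol} gives $\kappa S-T>(\kappa-c/e)S>0$ and $R-T>(c/e)(D-S)\ge0$. In view of the last inequality in \eqref{case2}, this contradicts \eqref{totals}.

Let $\ell>0$. Then $\cI$ has positive length, so $\kappa\ge3$. If $d=0$, there are $D$ active users with one stream each and $M+N=D+1$. This system is proper, hence feasible by \cite[Thm.~2]{RLL}. So assume $d\ge1$. The left side of \eqref{viol} is at least $dT$. It is also at least $eT-\ell(c+1)$, because $t_k\le c+1$. These two bounds give
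\[
\kappa S-T>\Big(\kappa-\frac cd\Big)S,\qquad
e(R-T)>c(D-S)+d\ell\ge\Big(c+\frac{d\ell}D\Big)(D-S).
\]
They contradict \eqref{totals} once we show that
\begin{equation}\label{key}
\Big(\kappa-\frac cd\Big)\Big(c+\frac{d\ell}D\Big)\ge e .
\end{equation}
By \eqref{case2}, $c\le(\kappa(d+1)-1)/2$. This implies $c\le(\kappa-1)d$, by integrality if $d=1$ and by $\kappa\ge3$ if $d\ge2$. There are three possibilities.
\begin{itemize}
\item If $c\ge d$, concavity in $c$ gives $(\kappa-c/d)c\ge(\kappa-1)d\ge e$.
\item If $c<d$ and $(\kappa-1)c\ge e$, then $(\kappa-c/d)c\ge e$ directly.
\item Otherwise $(\kappa-1)c\le d$. Then $x=c/d\le1/(\kappa-1)\le1/2$, $d\ge2$, and $\theta=d/\bar d>2/3$. Also $x^2(K-\ell)\le\kappa/(\kappa-1)^2\le3/4$. By \eqref{case2} and $\bar d=e-\ell/K$, the left side of \eqref{key} equals
\[
\Big(\kappa-\frac c{\bar d}\Big)c-\frac{x^2\theta(K-\ell)}K+\frac{(\kappa-x)\theta\ell}K
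\ \ge\ e+\frac\ell K\Big(-1-\frac34\theta+\frac52\theta\Big)\ >\ e .
\]
\end{itemize}
This proves \eqref{key} and completes the proof of achievability.

\smallskip\noindent\emph{The upper bound.}
We first show that, for every rational $\sigma\in\Gamma$ and every real $\vd\ge0$,
\begin{equation}\label{outer}
(\vd,N\one-\vd)\in\conv\cS(M\one,N\one)\quad\Longrightarrow\quad(1+\sigma)\bar d\le\max\{\sigma M,N\}.
\end{equation}
This is clear for $\sigma=0$. Otherwise choose an integer $h\ge1$ such that $m=h\max\{M,N/\sigma\}$ and $n=\sigma m$ are integers. By the achievability just proved, $m\one$ is feasible with $Km-n$ transmit and $m+n$ receive antennas. So Theorem~\ref{thm:main}(b) gives $\sigma\sum_js'_j\le\sum_kt'_k$ for all $(\vs',\vt')\in\cS(m\one,n\one)$. If $(\vs,\vt)\in\cS(M\one,N\one)$, then $(h\vs,\,h\vt+(n-hN)\one)\in\cS(m\one,n\one)$ by \eqref{sat} and (P3). Therefore
\[
\sigma\sum_js_j+\sum_k(N-t_k)\le Kn/h=K\max\{\sigma M,N\}.
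\]
This inequality passes to the convex hull and yields \eqref{outer}.

Now let $\vd$ be feasible. From \eqref{count} and $\sum_kd_k^2\ge D^2/K$ we get $(K+1)\bar d\le M+N$, so $\cI$ is nonempty. Since $\bar d\le\min\{M,N\}$, it meets $[0,\kappa]$. If it misses $\Gamma$, it lies in a gap $(\sigma',\sigma'')$. Then $N<(1+\sigma'')\bar d$, and $M<(K-\sigma')\bar d=(1+1/\sigma'')\bar d$ by \eqref{gap}. This contradicts \eqref{outer} for $\sigma=\sigma''$.
\end{IEEEproof}

\section{Determining the DoF Achievable via Arbitrary Schemes}

By \eqref{feas}, linear alignment in one channel use is governed by the finite set $\cS(\vM,\vN)$. We now show that allowing channel extensions, or arbitrary codes, replaces this set by its convex hull. Let
\[
\cD^*=\{\vd\in\mathbb R_+^K\mid(\vd,\vN-\vd)\in\conv\cS(\vM,\vN)\}.
\]
This polytope is usually larger than the convex hull of the feasible tuples, because the points $(\vs,\vt)$ being averaged need not satisfy $\vs+\vt\le\vN$.

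\begin{thm}\label{thm:region}
Let $K$, $\vM$ and $\vN$ be arbitrary.
\begin{enumerate}
\item[(a)] For Lebesgue almost every constant channel, $\cD=\cD^*$.
\item[(b)] The DoF region of a generic $L$-fold extension is contained in $L\cD^*$. Every point of $\cD^*$ is a limit of tuples $\vd'/L$, where $\vd'$ is achieved by linear interference alignment on a generic $L$-fold extension.
\end{enumerate}
\end{thm}

\begin{corollary}\label{co:conj}
For almost every channel the following hold.
\begin{enumerate}
\item[(a)] Multiplying all numbers of antennas by $h$ multiplies $\cD$ by $h$. Exchanging $\vM$ and $\vN$ leaves $\cD$ unchanged.
\item[(b)] In the setting of Theorem~\ref{thm:sym},
\[
\eta=K\max\Big\{\delta,\frac{MN}{M+N}\Big\}.
\]
If $M^2+N^2\le(K-1)MN$, then $\eta=KMN/(M+N)$.
\item[(c)] In the same setting, every proper balanced tuple in $\cD$ is feasible.
\end{enumerate}
\end{corollary}

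\begin{IEEEproof}
(a) We have $h\,\cS(\vM,\vN)\subseteq\cS(h\vM,h\vN)\subseteq h\conv\cS(\vM,\vN)$. The first inclusion is \eqref{sat}. The second is (P4), applied to a direct sum of $h$ generic tuples. The statement on exchanging $\vM$ and $\vN$ follows from (P2).

(b) Averaging $(M\one,N\one)$ and $(0,0)$, with weight $N/(M+N)$ on the first, shows that $\frac{MN}{M+N}\one\in\cD^*$. Theorem~\ref{thm:sym}, applied to scaled systems, and part (a) show that $\delta\one\in\cD^*$. For the upper bound we use \eqref{outer}. If $N/M\in\Gamma$, which holds when $M^2+N^2\le\kappa MN$, then $\sigma=N/M$ gives $\bar d\le MN/(M+N)$. If $N/M$ lies in a gap $(\sigma',\sigma'')$, its two endpoints and \eqref{gap} give $\bar d\le\min\{M/(K-\sigma'),N/(1+\sigma')\}\le\delta$. If $N/M>\kappa$, then $\sigma=\kappa$ and $\bar d\le M$ give $\bar d\le\min\{M,N/K\}\le\delta$.

(c) The upper bound in Theorem~\ref{thm:sym} used only \eqref{count} and $\vd\in\cD^*$. So $D\le K\delta$, and $\vd$ is feasible.
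\end{IEEEproof}

\subsection{Further Preliminaries}

The proof of Theorem~\ref{thm:region} uses three more known results. Let $W$ be a complex random vector with finite second moment, and let $Z$ be independent standard complex Gaussian noise. Put $\Phi(W)=I(W;W+Z)$, in nats. Let $\bE_W(\gamma)$ be the error covariance of the conditional mean estimate of $W$ from $\sqrt\gamma\,W+Z$.

\begin{fact}[Guo, Shamai and Verd\'u \cite{GSV}]\label{f:mmse}
For $a>0$, we have $\Phi(\sqrt a\,W)=\int_0^a\tr\bE_W(\gamma)\,d\gamma$.
\end{fact}

\begin{fact}[Matroid intersection, in the form of \cite{Lovasz}]\label{f:lov}
For finitely many column vectors $\mathbf u_\alpha$ and row vectors $\mathbf v_\alpha$, the maximum over scalars $x_\alpha$ of $\rank\sum_\alpha x_\alpha\mathbf u_\alpha\mathbf v_\alpha$ equals the minimum over index sets $\mathcal A$ of $\rank\{\mathbf u_\alpha\}_{\alpha\in\mathcal A}+\rank\{\mathbf v_\alpha\}_{\alpha\notin\mathcal A}$.
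\end{fact}

\begin{fact}[{Aka, Breuillard, Rosenzweig and de Saxc\'e \cite[Thms.~1.5 and 1.10]{ABRS}}]\label{f:abrs}
Let $L>1$, and let $\Psi(\omega)$ be a real matrix depending analytically on a point $\omega$ of a connected open subset of Euclidean space. Suppose that each real subspace $\mathcal E$ satisfies $\dim\Psi(\omega)\mathcal E\ge(\dim\mathcal E)/L$ for some $\omega$. Then for almost every $\omega$ and every $\epsilon>0$ there is $c>0$ such that $\|\Psi(\omega)\mathbf v\|\ge c\|\mathbf v\|^{1-L-\epsilon}$ for all nonzero integer vectors $\mathbf v$.
\end{fact}

\subsection{Proof of Theorem~\ref{thm:region}: The Outer Bound}

\begin{IEEEproof}
We begin with some consequences of Fact~\ref{f:mmse}. Comparison with linear estimators gives $\bE_W(\gamma)\preceq\bI/\gamma$ and $\tr\bE_W(\gamma)\le\mathbb E\|W\|^2$. If $\|\bA\|\le1$, then $\sqrt\gamma\,\bA W+Z$ can be simulated from $\sqrt\gamma\,W+Z$ by applying $\bA$ and adding independent noise. Hence
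\begin{equation}\label{degr}
\Phi(\bA W)\le\Phi(W),\qquad\tr\bE_{\bA W}(\gamma)\ge\tr\big(\bA\bE_W(\gamma)\bA^H\big)\qquad(\|\bA\|\le1).
\end{equation}
Also, $\Phi(\sqrt a\,W)\le\Phi(W)+(\dim W)\log a$ for $a\ge1$.

Consider a code of block length $n$ and power $\rho\ge1$, with independent codewords $X_1,\dots,X_K$. Matrices act on codewords letter by letter. The constants in $O(n)$ below depend on neither $\rho$ nor the code. By the preceding paragraph, any fixed matrix $\bA$ and any $n$-letter vector $W$ satisfy
\begin{equation}\label{fixed}
\Phi(\bA W)\le\Phi(W)+O(n).
\end{equation}

Fix positive integer weights $\vmu,\vnu$ and $\epsilon>0$. Let $f$ be the maximum of $\vmu\cdot\vs-\vnu\cdot\vt$ over the subrepresentations of the cross channels $\bH$. Take a point of the orbit close to the limit in Lemma~\ref{l:scale}(ii), shrink it slightly, and add a small multiple of $\bI$ to each $\bC_j$. This gives a solution of \eqref{scaled} with
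\[
\bB_{kj}=\bF_k\bH_{kj}\bG_j,\qquad\sum_j\tr\bC_j\le f+\epsilon,
\]
where $\bF_k$ and $\bG_j$ are invertible.

Let $W_j=\bG_j^{-1}X_j$ and $W=(W_1,\dots,W_K)$. Let $J_k=\sum_{j\ne k}\bH_{kj}X_j$ be the interference at receiver $k$. The block row $\bA_k=\nu_k^{-1/2}[\bB_{kj}]_j$, with $\bB_{kk}=\mathbf0$, has norm at most one, and $\bA_kW=\nu_k^{-1/2}\bF_kJ_k$. Since the $W_j$ are independent, $\bE_W$ is block diagonal with blocks $\bE_{W_j}$. So \eqref{degr} and \eqref{scaled} give
\[
\sum_k\nu_k\tr\bE_{\bA_kW}\ge\sum_{k\ne j}\tr\big(\bB_{kj}^H\bB_{kj}\bE_{W_j}\big)\ge\sum_j\mu_j\tr\bE_{W_j}-\sum_j\tr\big(\bC_j\bE_{W_j}\big).
\]
Integrate over $0\le\gamma\le1$. The last sum is $O(n\rho)$ for $\gamma\le1/\rho$, and at most $n(f+\epsilon)/\gamma$ for $\gamma\ge1/\rho$. By Fact~\ref{f:mmse} and \eqref{fixed},
\begin{equation}\label{ajn}
\sum_j\mu_j\Phi(X_j)-\sum_k\nu_k\Phi(J_k)\le n(f+\epsilon)\log\rho+O(n).
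\end{equation}
This is the noisy form of the inequality of \cite{AJN}. Its derivation follows the proof of the entropy power inequality in \cite{VG}.

Let $Y_k$ be the output at receiver $k$. Fano's inequality gives $nR_k\le I(X_k;Y_k)+o(n)$ for achievable rates. We bound the mutual information in two ways:
\begin{align*}
I(X_k;Y_k)&\le\Phi(\bH_{kk}X_k)\le\Phi(X_k)+O(n),\\
I(X_k;Y_k)&=\Phi(\bH_{kk}X_k+J_k)-\Phi(J_k)\le nN_k\log\rho-\Phi(J_k)+O(n).
\end{align*}
Add these with weights $\mu_k$ and $\nu_k$, sum over $k$, and use \eqref{ajn}. Letting $n\to\infty$, then $\rho\to\infty$, and then $\epsilon\to0$, we find that every $\vd\in\cD$ satisfies
\begin{equation}\label{facet}
(\vmu+\vnu)\cdot\vd\le\vnu\cdot\vN+f .
\end{equation}
For generic $\bH$, the right side is the maximum of the linear form $(\vmu,\vnu)$ on
\[
\mathcal P=\conv\{(\vs,\vN-\vt)\mid(\vs,\vt)\in\cS(\vM,\vN)\}.
\]
By homogeneity and continuity, \eqref{facet} extends to all real $\vmu,\vnu\ge0$. By (P1), the polytope $\mathcal P$ is closed downward in $\mathbb R_+^{2K}$, so these forms cut it out. Hence $(\vd,\vd)\in\mathcal P$, that is, $\vd\in\cD^*$.

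The derivation of \eqref{facet} is valid for every fixed channel. For a generic $L$-fold extension, (P4) shows that its right side is at most $L$ times the value above. This gives the outer bound $L\cD^*$.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:region}: Achievability}

We apply the monomial construction of \cite{CJ} to several subrepresentations at once. Rational points are dense in $\cD^*$, so fix a rational $\vd\in\cD^*$ and write
\[
(\vd,\vN-\vd)=\frac1q\sum_{i=1}^q(\vs^i,\vt^i),\qquad(\vs^i,\vt^i)\in\cS(\vM,\vN),\quad q\ge2,
\]
with repetitions allowed.

We first choose the subrepresentations holomorphically. Let $\mathcal Z_i$ be the set of tuples $(\bQ_j,\bP_k,\hat\bH_{kj})$ in which $\bQ_j$ and $\bP_k$ are invertible, of sizes $M_j$ and $N_k$, and the lower left $(N_k-t_k^i)\times s_j^i$ block of $\hat\bH_{kj}$ is zero. It is open in a linear space. The map $\pi_i:\mathcal Z_i\to\cR(\vM,\vN)$ given by $\bH_{kj}=\bP_k\hat\bH_{kj}\bQ_j^{-1}$ is onto, by the definition of $\cS$. Let $\bS_j^i$ be the first $s_j^i$ columns of $\bQ_j$, let $\bT_k^i$ be the first $t_k^i$ columns of $\bP_k$, and let $\bG_{kj}^i$ be the upper left $t_k^i\times s_j^i$ block of $\hat\bH_{kj}$. Then
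\begin{equation}\label{inter}
\bH_{kj}\bS_j^i=\bT_k^i\bG_{kj}^i\qquad(k\ne j).
\end{equation}
By Sard's theorem, almost every tuple of cross channels is a regular value of all the $\pi_i$. The implicit function theorem then gives a ball $\Omega_0$ around it, balls $\Omega_i$, and biholomorphic maps of $\Omega_0\times\Omega_i$ onto open subsets of $\mathcal Z_i$, under which $\pi_i$ becomes the projection to $\Omega_0$. For fixed $i$, the entries of the matrices $\bG_{kj}^i$ are distinct coordinates on $\mathcal Z_i$. They are therefore algebraically independent functions on $\Omega_0\times\Omega_i$. Pad each of these $q$ families of functions with new variables, to a common size $r$.

Let $\Omega$ be the product of $\Omega_0,\dots,\Omega_q$ and a linear space whose coordinates are the padding variables, the direct channels $\bH_{kk}$, and scalars $z_1,\dots,z_q$. Let $\mathcal M_i(m)$ be the set of monomials of degree at most $m$ in the $i$-th family. It consists of $u_m=\binom{m+r}r$ linearly independent functions. Fix $m$, put $L=qu_{m+1}$, and define the block rows
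\[
\bV_k^+=\big[z_i\,g\,\bS_k^i\big]_{i,\ g\in\mathcal M_i(m+1)},\qquad
\bW_k=\big[z_i\,g\,\bT_k^i\big]_{i,\ g\in\mathcal M_i(m+1)},\qquad
\Psi_k=\big[\bH_{kk}\bV_k^+,\ \bW_k\big].
\]
These are holomorphic on $\Omega$ and have $Ld_k$, $L(N_k-d_k)$ and $LN_k$ columns, respectively. Let $\bV_k$ consist of the $qu_md_k$ columns of $\bV_k^+$ with $g\in\mathcal M_i(m)$. By \eqref{inter}, there are constant integer matrices $\bA_{kj}$ with
\begin{equation}\label{align}
\bH_{kj}\bV_j=\bW_k\bA_{kj}\qquad(k\ne j).
\end{equation}
Thus the interference is aligned. The next lemma separates it from the desired signal.

\begin{lemma}\label{l:stack}
For almost all $(\omega_1,\dots,\omega_L)\in\Omega^L$, the square matrix obtained by stacking $\Psi_k(\omega_1),\dots,\Psi_k(\omega_L)$ is nonsingular.
\end{lemma}

\begin{IEEEproof}
The determinant is holomorphic on the connected set $\Omega^L$, so one nonzero value suffices. For $\cT\subseteq[L]=\{1,\dots,L\}$, let $\bV(\cT)$ and $\bW(\cT)$ be the stacks of $\bV_k^+(\omega_l)$ and of $\bW_k(\omega_l)$ over $l\in\cT$.

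Both $\bV([L])$ and $\bW([L])$ can have full column rank. Indeed, split the points into $q$ groups of size $u_{m+1}$, and set $z_i=1$ on group $i$ and $z_i=0$ elsewhere. Choose the points of group $i$ so that the evaluation matrix of $\mathcal M_i(m+1)$ is invertible. The claim follows because $\bS_k^i$ and $\bT_k^i$ have full column rank at every point.

The almost sure rank of $\bV(\cT)$ is submodular in $\cT$ and depends only on $|\cT|$. It is therefore concave in $|\cT|$, and the same holds for $\bW(\cT)$. So we can fix points at which
\[
\rank\bV(\cT)\ge|\cT|\,d_k,\qquad\rank\bW(\cT)\ge|\cT|\,(N_k-d_k)\qquad\forall\,\cT .
\]
Let the $Ld_k$ rows of $[\bU_1,\dots,\bU_L]$ be a basis of the left null space of $\bW([L])$. The vectors of this null space that are supported on the blocks in $\cT$ form the left null space of $\bW(\cT)$, which has dimension at most $|\cT|d_k$. Hence $\rank[\bU_l]_{l\notin\cT}\ge(L-|\cT|)d_k$, and
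\begin{equation}\label{cut}
\rank[\bU_l]_{l\notin\cT}+\rank\bV(\cT)\ge Ld_k\qquad\forall\,\cT .
\end{equation}

The stack of the $\Psi_k(\omega_l)$ is nonsingular exactly when $\sum_l\bU_l\bH_{kk}(\omega_l)\bV_k^+(\omega_l)$ is. The direct channels occur in neither $\bU_l$ nor $\bV_k^+$, so their entries are still free. Apply Fact~\ref{f:lov} to all pairs of a column of $\bU_l$ and a row of $\bV_k^+(\omega_l)$, for $l\in[L]$. For any set $\mathcal A$ of pairs and each $l$, either every column of $\bU_l$ occurs in $\mathcal A$, or every row of $\bV_k^+(\omega_l)$ occurs outside $\mathcal A$. So \eqref{cut} shows that rank $Ld_k$ is attained.
\end{IEEEproof}

\begin{IEEEproof}[Proof of achievability in (b)]
Use the channels at $\omega_1,\dots,\omega_L$ as the $L$ diagonal blocks. Transmitter $j$ uses the stack of the $\bV_j(\omega_l)$ as its beamformer. Receiver $k$ inverts the matrix of Lemma~\ref{l:stack} and keeps the coordinates that belong to $\bH_{kk}\bV_k$. By \eqref{align}, this solves \eqref{IA} with $d'_k=qu_md_k$ streams. The set of $L$-fold channels admitting such a solution is constructible and has positive measure, so it is generic. Finally, $\vd'/L=(u_m/u_{m+1})\vd\to\vd$ as $m\to\infty$.
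\end{IEEEproof}

\begin{IEEEproof}[Proof of achievability in (a)]
We use real interference alignment \cite{MGMK,GMK}, with the receive antennas processed jointly as in \cite{ZW}. Regard $\Psi_k(\omega)$ as a real $2N_k\times2LN_k$ matrix. The stack in Lemma~\ref{l:stack} is injective, so every real subspace $\mathcal E$ satisfies $\dim\mathcal E\le\sum_l\dim\Psi_k(\omega_l)\mathcal E$. Thus Fact~\ref{f:abrs} applies to each $\Psi_k$. Fix a point $\omega$ at which its conclusion holds for all $k$, and fix $\epsilon>0$.

Let the entries of $\mathbf b_j\in\C^{qu_md_j}$ have independent real and imaginary parts, uniform on the integers in $[-Q,Q]$. Transmitter $j$ sends $Q^{L-1+2\epsilon}\bV_j(\omega)\mathbf b_j$, which has power $O(Q^{2L+4\epsilon})$. By \eqref{align}, receiver $k$ observes
\[
\mathbf y_k=Q^{L-1+2\epsilon}\,\Psi_k(\omega)\mathbf v_k+\mathbf z_k .
\]
Here $\mathbf v_k$ is a Gaussian integer vector of norm $O(Q)$ that contains $\mathbf b_k$ as a subvector. By Fact~\ref{f:abrs}, distinct values of $\mathbf v_k$ give noiseless outputs at distance at least a constant times $Q^\epsilon$. So $\mathbf b_k$ is recovered with error probability tending to zero as $Q\to\infty$. Fano's inequality gives
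\[
I(\mathbf b_k;\mathbf y_k)\ge(1-o(1))\,2qu_md_k\log Q .
\]
These rates are achieved simultaneously by independent random codes that treat interference as noise. Hence $qu_m\vd/(L+2\epsilon)\in\cD$.

By Fubini's theorem, such a point $\omega$ exists over almost every channel whose cross part lies in $\Omega_0$. Countably many balls $\Omega_0$ cover almost all cross channels, and there are countably many choices of $\vd$ and $m$. Since $\cD$ is closed, letting $\epsilon\to0$ and $m\to\infty$ gives $\cD^*\subseteq\cD$ for almost every channel.
\end{IEEEproof}

We close this section with three remarks.
\begin{enumerate}
\item Membership in $\cD^*$ is also a linear programming problem. By Lemma~\ref{l:scale} and the discussion after \eqref{facet}, a tuple $\vd\ge0$ lies in $\cD^*$ exactly when $(\vmu+\vnu)\cdot\vd\le\vnu\cdot\vN+\sum_j\tr\bC_j$ for all solutions of \eqref{scaled} with $\bB\in\cR(\vM,\vN)$ and $\vmu,\vnu\ge0$. As before, Fact~\ref{f:kt} turns \eqref{scaled} into linear constraints on the weights and the spectra.
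\item ``Almost every'' in Theorem~\ref{thm:region}(a) cannot be replaced by ``generic.'' Already for real single antenna channels, rational coefficients lose DoF \cite{EO}.
\item For unequal numbers of antennas our answers are linear programs and not closed formulas. Their size is polynomial in the numbers of antennas, not in the logarithms of these numbers. We have also not determined the DoF of linear schemes for a prescribed extension length $1<L<\infty$.
\end{enumerate}

\section{Numerical Examples}

The values in this section are computed from the formulas above. The experiment in \cite{RLL} uses three antennas per node. It finds a gap of up to one DoF between the WMMSE algorithm and the upper bound, and leaves open which of the two is responsible. By Theorem~\ref{thm:sym}, the optimum for $K\ge3$ is $\lfloor6K/(K+1)\rfloor$, which is $4$ for $K=3,4$ and $5$ for all $K\ge5$. This is the largest integer total allowed by \eqref{count}. So the bound of \cite{RLL} is attained, and the gap is not a weakness of the bound.

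The table lists some cases with $K=4$, where $\Gamma=\{0,\frac13,\frac38,\dots\}\cup[\frac{3-\sqrt5}2,\frac{3+\sqrt5}2]\cup\{\dots,\frac{21}8,\frac83,3\}$.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$(M,N)$ & counting bound $\frac{K(M+N)}{K+1}$ & linear optimum $\lfloor K\delta\rfloor$ & total DoF $\eta$\\
\hline
$(3,3)$ & $24/5$ & $4$ & $6$\\
$(7,8)$ & $12$ & $12$ & $224/15$\\
$(11,29)$ & $32$ & $32$ & $32$\\
$(5,15)$ & $16$ & $15$ & $15$\\
\hline
\end{tabular}
\end{center}
\medskip
In the second and third rows the counting bound is attained, although the number of streams per user divides neither $M$ nor $N$. In the last row, four streams per user are proper but infeasible.

\end{document}
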